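\documentclass[11pt,a4paper]{amsart}
\usepackage[text={155mm,215mm},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ud}{\underline{d}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\an}[1]{\langle #1\rangle}
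\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{The homotopy classification of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 3$ we classify the smooth complete intersections of complex dimension $n$ up to homotopy equivalence, with no restriction on the multidegree. The total degree, the Euler characteristic, the signature, and the fibre homotopy type of the stable normal bundle over $\CP^{\lfloor n/2\rfloor}$ form a complete set of invariants.

We also prove a homotopy analogue of Kreck's stable diffeomorphism theorem. For $k\geq 2$, it classifies all closed, simply-connected $4k$-manifolds up to homotopy equivalence and connected sum with copies of $S^{2k}\times S^{2k}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 3$ and let $\ud=(d_1,\dots,d_r)$ be a list of positive integers. The \emph{complete intersection} $X_n(\ud)$ is a transverse intersection of hypersurfaces of degrees $d_1,\dots,d_r$ in $\CP^{n+r}$. It is a closed, simply-connected $2n$-manifold whose diffeomorphism type depends only on $n$ and $\ud$. Its \emph{total degree} is $d:=d_1\cdots d_r$. Write $\gamma$ for the hyperplane line bundle over $\CP^\infty$, write $\gamma^a$ for its $a$th tensor power, and set
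\[V(\ud):=\sum_{i=1}^r(\gamma^{d_i}-\gamma).\]
The map $X_n(\ud)\to\CP^\infty$ is $n$-connected, and the stable normal bundle of $X_n(\ud)$ is the pullback of $V(\ud)-(n{+}1)\gamma$. We define
\[J_n(\ud)\in J(\CP^{\lfloor n/2\rfloor})\]
to be the stable fibre homotopy class of the restriction of $V(\ud)$. Finally, let $W_g$ be the connected sum of $g$ copies of $S^n\times S^n$.

Classical surgery takes the homotopy type of a manifold as its input, whereas Kreck's modified surgery~\cite{Kreck} begins with only half of the skeleton. Conway, Crowley, Powell and Sixt~\cite{CCPS} measured the gap between the two theories by counting the homotopy types in a stable diffeomorphism class. They found arbitrarily many, among certain $4k$-manifolds $N_{a,b}$ which admit $2k$-connected maps to $\CP^\infty$. The best known manifolds with this half-skeleton are the complete intersections. Kreck chose them to illustrate his theory precisely because their homotopy classification was not known \cite[Sections~1 and~2]{Kreck}. Our main theorem supplies this classification.

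\begin{theorem}\label{thm:main}
Let $n\geq 3$. The complete intersections $X=X_n(\ud)$ and $X'=X_n(\ud')$ are homotopy equivalent if and only if
\begin{enumerate}[(i)]
\item $d=d'$,
\item $J_n(\ud)=J_n(\ud')$,
\item $\sign(X)=\sign(X')$ if $n$ is even, and
\item $\chi(X)=\chi(X')$.
\end{enumerate}
Conditions {\rm(i)--(iii)} hold if and only if $X\# W_g\simeq X'\# W_{g'}$ for some $g$ and $g'$.
\end{theorem}

All four invariants can be computed from the multidegree; for $J_n$ one uses the description of the finite group $J(\CP^\ell)$ recalled in Section~\ref{ss:facts}. The $p$-primary part of $J_n(\ud)$ depends only on the powers of $p$ dividing the $d_i$, as we explain in Section~\ref{ss:reduction}. This gives the following special case.

\begin{corollary}
Let $n\geq 3$ and suppose that $\bigoplus_i\Z/d_i\cong\bigoplus_i\Z/d_i'$, as happens when $d=d'$ is square-free. Then $X_n(\ud)\simeq X_n(\ud')$ if and only if their Euler characteristics and signatures agree.
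\end{corollary}

Earlier results placed conditions on the total degree. When $d$ has no prime factor less than $(n{+}3)/2$, the class $J_n(\ud)$ is zero. In that case the classification is due to Libgober and Wood~\cite{LW} for odd $n$, and to Fang~\cite{Fang} for even $n$. Astey, Gitler, Micha and Pastor~\cite{AGMP} studied the opposite situation, in which $d$ is divisible by high powers of the small primes. Theorem~\ref{thm:main} covers everything in between. For instance, let $p$ and $n$ be odd, with $p$ prime. Then $X_n(p^a,p^{a+2})$ and $X_n(p^{a+1},p^{a+1})$ become homotopy equivalent after connected sums with copies of $S^n\times S^n$ exactly when $n<2(p{-}1)p^a$; see Remark~\ref{rem:example}. Here the exponent of $p$ in $d$ can be as small as about $2\log_pn$.

The classification up to diffeomorphism is a different question, for which we refer to \cite{Kreck,CN,Shen}. The manifolds compared in Theorem~\ref{thm:main} need not have the same Pontryagin classes.

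\medskip

The reason that only $\CP^{\lfloor n/2\rfloor}$ appears is a general one. Let $R:=\tau_{\leq n-1}\Sp$ be the truncated sphere spectrum. The normal bundle of a closed, oriented $2n$-manifold $M$ determines an oriented $R$-line bundle, classified by a map to $BSL_1(R)\simeq\tau_{\leq n}BSG$. Consider the Moore--Postnikov factorisation
\[M\longrightarrow P\xrightarrow{\ \cL\ }BSL_1(R)\]
in which the first map is $n$-connected and the homotopy fibre of $\cL$ has no homotopy groups in degrees $\geq n$. The Pontryagin--Thom class of $M$ gives an element $[M]$ of the twisted homology group $R_{2n}(P;\cL)$. We call $(P,\cL,[M])$ the \emph{fundamental triple} of $M$. An isomorphism of triples is a homotopy equivalence over $BSL_1(R)$ which preserves the given classes.

\begin{theorem}\label{thm:triple}
Let $n\geq 4$ be even, and let $M$ and $M'$ be closed, oriented, simply-connected $2n$-manifolds. There is an orientation-preserving homotopy equivalence $M\# W_g\simeq M'\# W_{g'}$ for some $g$ and $g'$ if and only if $M$ and $M'$ have equal signatures and isomorphic fundamental triples.
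\end{theorem}

The name comes from the triples of Hendriks~\cite{Hendriks} and Baues--Bleile~\cite{BB}, which use ordinary homology and almost the whole skeleton. In dimension~$4$, homotopy equivalence up to stabilisation was studied by Kasprowski, Nicholson and Vesel\'a~\cite{KNV}. The manifolds $N_{a,b}$ of \cite{CCPS} show that the stabilisation in Theorem~\ref{thm:triple} cannot be omitted, even when the Euler characteristics agree.

\subsection*{Power maps}
Crowley and Nagy~\cite{CN} identified the Pontryagin--Thom class of $X_n(\ud)$ with the product of the fibrewise power maps $\gamma\to\gamma^{d_i}$. Our main task is to show that, over $\CP^\ell$, this product is determined by its degree and its spherical fibration. The obstructions are built from the unknown even stems $\pi_2^s,\dots,\pi_{2\ell}^s$. The argument of Kreck and Traving \cite[Section~8]{Kreck} disposes of such obstructions using the vanishing line in the Adams spectral sequence, and so it needs the exponent of $p$ in $d$ to grow linearly with $\ell$.

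We instead iterate the degree $p$ self-map of $\CP^\infty$. Roughly speaking, an obstruction of Adams filtration $s$ vanishes on the first $(p{-}1)s$ cells, and for this reason its pullback has filtration $s+(p{-}1)s=ps$. Thus logarithmically many factors of $p$ suffice. A single step resembles the constructions of equivariant maps of spheres by Stolz~\cite{StolzLevel} and Meyer~\cite{Meyer}, which were iterated by Crabb~\cite{Crabb}, and the iteration resembles Dwork's trick in $p$-adic analysis. To control the spherical fibrations along the way we use Stolz's Adams filtration estimate for connective covers~\cite{Stolz}, whose odd-primary version appears in \cite[Section~10]{BHS}.

\subsection*{Organisation}
In Section~\ref{s:triple} we prove Theorem~\ref{thm:triple}. In Section~\ref{s:ci} we reduce Theorem~\ref{thm:main} to a statement about power maps, Theorem~\ref{thm:power}, which is proved in Section~\ref{s:power}.

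\subsection*{Conventions}
Manifolds are smooth and oriented unless stated otherwise. We write $Z^\xi$ for the Thom spectrum of a virtual bundle $\xi$ over $Z$, and $S^\xi$ for its stable spherical fibration. Stable normal bundles have rank zero. We often omit pullbacks of bundles from the notation. The $(j{-}1)$-connected cover of $Z$ is denoted by $Z\an{j}$.

\section{Simply-connected $4k$-manifolds up to homotopy equivalence and stabilisation}\label{s:triple}

We begin with a lemma which is also needed in Section~\ref{s:ci}, and in which $n$ may have either parity. For $R$-line bundles and their Thom spectra we refer to \cite{ABGHR}. For a virtual bundle $\xi$ of rank zero we have $R_*(P;\xi)=\pi_*(P^\xi\wedge R)$.

\begin{lemma}\label{lem:lift}
Let $Q\to P$ be $n$-connected and let $\xi$ be a virtual bundle of rank zero over $P$. If $a\in\pi_{2n}(P^\xi)$ and $b\in R_{2n}(Q;\xi)$ have the same image in $R_{2n}(P;\xi)$, then some element of $\pi_{2n}(Q^\xi)$ maps to both $a$ and $b$. The same holds after tensoring with the $p$-adic integers $\Z_p$.
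\end{lemma}

\begin{proof}
The fibres of $Q^\xi\to P^\xi$ and of $\Sp\to R$ are both $(n{-}1)$-connected. Their smash product is therefore $(2n{-}1)$-connected. It is the fibre of the map from $Q^\xi$ to the homotopy pullback of $P^\xi\to P^\xi\wedge R\leftarrow Q^\xi\wedge R$, so this map is onto on $\pi_{2n}$. The last assertion follows from the flatness of $\Z_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triple}]
The collapse map $M\# W_1\to M$ is an $n$-connected normal map which is normally bordant to the identity. Hence stabilisation preserves the triple. An orientation-preserving homotopy equivalence also preserves the triple, by the uniqueness of the Spivak fibration together with its reduction~\cite{WallPoincare}. Both operations preserve the signature, so the conditions are necessary.

Conversely, identify the two triples, and let $Q$ be the homotopy pullback of $M\to P\leftarrow M'$. This space is simply-connected and of finite type, and both projections are $n$-connected. The fibre of the map from the homotopy pushout $M\cup_QM'$ to $P$ is the join of two $(n{-}1)$-connected spaces. So this map is $(2n{+}1)$-connected, and the Mayer--Vietoris sequence
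\[R_{2n}(Q;\cL)\to R_{2n}(M;\cL)\oplus R_{2n}(M';\cL)\to R_{2n}(P;\cL)\]
is exact. Choose $b\in R_{2n}(Q;\cL)$ which maps to the classes of both $M$ and $M'$. Apply Lemma~\ref{lem:lift} to $Q\to M'$ and $\nu_{M'}$. We obtain an element of $\pi_{2n}(Q^{\nu_{M'}})$ which lifts both $b$ and the Pontryagin--Thom class of $M'$. Represent it by a normal map $Y\to Q$. After surgery below the middle dimension we may assume that this map is $n$-connected.

The composite $Y\to M'$ is then an $n$-connected normal map, normally bordant to the identity. By \cite[Theorem~C]{Kreck}, $Y$ and $M'$ become diffeomorphic after connected sums with suitable numbers of copies of $S^n\times S^n$. It remains to show that $Y\simeq M\# W_g$ for some $g$.

The composite $f\colon Y\to M$ is $n$-connected and of degree one. Hence $\ker(H_n(Y)\to H_n(M))$ is free, its intersection form is unimodular, and its elements are represented by embedded spheres which are null-homotopic in $M$. The $R$-line bundle of $Y$ is pulled back from $M$, and $\pi_n(BSG)\to\pi_n(BSL_1(R))$ is an isomorphism. So the normal bundles of these spheres are stably fibre homotopically trivial. In particular the form on the kernel is even. Its signature is $\sign(M')-\sign(M)=0$, so it is hyperbolic, say of rank $2g$.

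Use the Whitney trick to represent a hyperbolic basis by embedded spheres with no excess intersections. Let $W\subseteq Y$ be a boundary connected sum of the resulting $g$ plumbings. Its boundary is a homotopy sphere, so $Y$ is the topological connected sum of $Y/W$ and $W/\partial W$. The map $f$ is null-homotopic on $W$, and the induced map $Y/W\to M$ is a homology equivalence, hence a homotopy equivalence.

For each basis sphere, the image of its normal bundle under $J\colon\pi_{n-1}(SO_n)\to\pi_{2n-1}(S^n)$ is stably trivial and has Hopf invariant zero. As $n$ is even, this image is zero. So $W/\partial W\simeq W_g$ by \cite[Lemma~8]{Wall62}. The oriented homotopy type of a connected sum depends only on those of the summands~\cite{WallPoincare}, and therefore $Y\simeq M\# W_g$.
\end{proof}

\section{Complete intersections up to homotopy equivalence}\label{s:ci}

In Section~\ref{ss:power} we state our theorem on power maps. In Section~\ref{ss:normal} we use it to construct a degree one normal map to $X_n(\ud)$ and to control its Kervaire obstruction. Theorem~\ref{thm:main} is deduced in Section~\ref{ss:proofmain}.

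\subsection{Fibrewise power maps}\label{ss:power}
For an oriented virtual bundle $V$ of rank zero over a connected space $Z$, let $\pi^0(Z;V):=[Z^{-V},\Sp]$. This is the group of homotopy classes of stable sections of $S^V$. A section has a \emph{degree}, obtained by restricting to a point, and sections can be multiplied using the fibrewise smash product. A section of degree one is a fibre homotopy trivialisation, and is invertible.

For $a\mid b$, the fibrewise power map $\gamma^a\to\gamma^b$ defines a class $\theta_{a,b}\in\pi^0(\CP^\infty;\gamma^b-\gamma^a)$ of degree $b/a$. Let $[j]$ be the self-map of $\CP^\infty$ classifying $\gamma^j$. Then
\[\theta_{a,b}\,\theta_{b,c}=\theta_{a,c}\quad\text{and}\quad[j]^*\theta_{a,b}=\theta_{ja,jb}.\]
The identifications of complex virtual bundles implicit here are unique up to homotopy, since $K^{-1}(\CP^\infty)=0$. Set
\[\theta(\ud):=\prod_i\theta_{1,d_i}\in\pi^0(\CP^\infty;V(\ud)).\]
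If $d$ is even, order the entries so that $d_1$ is even and set $\ol\theta(\ud):=\theta_{2,d_1}\prod_{i>1}\theta_{1,d_i}$. Thus $\theta(\ud)=\theta_{1,2}\,\ol\theta(\ud)$.

We call sections $\sigma$ of $S^V$ and $\sigma'$ of $S^{V'}$ \emph{$p$-equivalent over $\CP^\ell$} if $\sigma'=\tau\sigma$ in $\pi^0(\CP^\ell;V')\otimes\Z_p$ for some $\tau\in\pi^0(\CP^\ell;V'-V)\otimes\Z_p$ of degree one.

\begin{theorem}\label{thm:power}
Let $\ell\geq 1$. Suppose that $d=d'$ and that $V(\ud)$ and $V(\ud')$ have the same class in $J(\CP^\ell)$.
\begin{enumerate}
\item For every prime $p$, the sections $\theta(\ud)$ and $\theta(\ud')$ are $p$-equivalent over $\CP^\ell$.
\item If $d$ is even and $\ell\geq 2$, then $\ol\theta(\ud)$ and $\ol\theta(\ud')$ are $2$-equivalent over $\CP^\ell$.
\end{enumerate}
\end{theorem}

\subsection{Construction of a degree one normal map}\label{ss:normal}
For a closed $2n$-manifold $Z$, Atiyah duality~\cite{Atiyah} gives $\pi^0(Z;\zeta)\cong\pi_{2n}(Z^{\zeta+\nu_Z})$. A map $j\colon Z'\to Z$ of such manifolds, with an isomorphism $\nu_{Z'}\cong j^*(\nu_Z+V)$, therefore induces homomorphisms
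\[j_!\colon\pi^0(Z';\zeta)\to\pi^0(Z;\zeta+V)\]
for $\zeta$ over $Z$. They satisfy the projection formula $j_!(j^*a\cdot b)=a\cdot j_!(b)$. The same holds with coefficients in $R$. The first part of the next lemma is due to Crowley and Nagy~\cite{CN}.

\begin{lemma}\label{lem:cover}
Let $X=X_n(\ud)$. There is an $n$-connected map $\iota\colon X\to\CP^n$ with $\nu_X\cong\iota^*(\nu_{\CP^n}+V(\ud))$ and $\iota_!(1)=\theta(\ud)$. If $d$ is even, then $\iota$ factors as
\[X\xrightarrow{\ \pi\ }\ol X\xrightarrow{\ \ol\iota\ }\CP^n,\]
where $\ol X$ is a closed $2n$-manifold, $\ol\iota$ is $n$-connected, $\ol\iota_!(1)=\ol\theta(\ud)$ and $\pi_!(1)=\ol\iota^{\,*}\theta_{1,2}$.
\end{lemma}

\begin{proof}
Choose forms $f_i$ of degree $d_i$ on $\CP^n$ whose zero sets are smooth and have normal crossings. In the total space of $r\gamma$, with fibre coordinates $w_i$, the equations $w_i^{d_i}=f_i$ cut out a submanifold transversely. This total space is the complement of $\CP^{r-1}$ in $\CP^{n+r}$, and the equations have no solution on that $\CP^{r-1}$. So the submanifold is $X_n(\ud)$. Let $\iota$ be the projection. Since $X$ is the transverse preimage of the section $(f_i)$ under the product of the power maps, the Pontryagin--Thom construction gives $\iota_!(1)=\theta(\ud)$.

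To define $\ol X$, replace $w_1$ by a fibre coordinate $y$ on $\gamma^2$ and the first equation by $y^{d_1/2}=f_1$. Then $X$ is obtained from $\ol X$ by solving $w_1^2=y$, and the other two formulae follow in the same way.

In both cases the same equations define an affine complete intersection of dimension $n+1$ which is smooth away from the origin. Its link is $(n{-}1)$-connected~\cite{Hamm}. This link is the homotopy fibre of the map from $X$, respectively $\ol X$, to $\CP^\infty$. Hence $\iota$ and $\ol\iota$ are $n$-connected.
\end{proof}

From now on we abbreviate $V(\ud)$ to $V$, $\theta(\ud')$ to $\theta'$, and so on. Let $\xi':=\nu_{\CP^n}+V'$.

\begin{proposition}\label{prop:normal}
Suppose that $d=d'$ and $J_n(\ud)=J_n(\ud')$. There is a degree one normal map $Y\to X$, with target bundle $\iota^*\xi'$, such that $Y$ and $X'$ are normally bordant over $(\CP^n,\xi')$. If $n\geq 5$ is odd, it can be chosen with vanishing Kervaire obstruction.
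\end{proposition}

\begin{proof}
By duality and the Pontryagin--Thom construction, such a normal map is given by a class $\tau\in\pi^0(X;V'-V)$ of degree one with $\iota_!\tau=\theta'$. The degree homomorphism on this group has finite kernel. So it suffices to find a solution $\tau_p$ in $\pi^0(X;V'-V)\otimes\Z_p$ for every prime $p$, and any such collection of solutions comes from an integral one.

Let $\ell:=\lfloor n/2\rfloor$. The cells of $(\CP^n,\CP^\ell)$ have dimension at least $n+1$, so restriction $R^0(\CP^n;\zeta)\to R^0(\CP^\ell;\zeta)$ is an isomorphism for every $\zeta$ of rank zero. By Theorem~\ref{thm:power}~(1), there is therefore a class $\tau_R\in R^0(\CP^n;V'-V)\otimes\Z_p$ of degree one with
\[\theta'=\tau_R\,\theta=\iota_!(\iota^*\tau_R)\in R^0(\CP^n;V')\otimes\Z_p.\]
Lemma~\ref{lem:lift}, applied to $\iota$ and $\xi'$, now provides $\tau_p$.

Let $n\geq 5$ be odd, and let $\eta\colon X\to G/O$ be the normal invariant. The Kervaire obstruction is
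\begin{equation}\label{eq:kervaire}
\an{v(X)^2\cup\eta^*\cK,[X]}.
\end{equation}
Here $v(X)$ is the total Wu class, and $\cK\in H^*(G/O;\F_2)$ is a universal class which is primitive with respect to Whitney sum \cite{RS,BMM}. The class $\eta^*\cK$ depends only on $\tau_2$, which we now choose with more care.

If $d$ is even, apply the argument above to $\ol\iota$, using Theorem~\ref{thm:power}~(2). This gives a $2$-adic class $\ol\tau$ of degree one on $\ol X$ with $\ol\iota_!\ol\tau=\ol\theta{}'$. Put $\tau_2:=\pi^*\ol\tau$. By the projection formula, $\iota_!\tau_2=\theta_{1,2}\ol\theta{}'=\theta'$. The class $v(X)$ is pulled back from $\CP^n$, so the whole cohomology class in \eqref{eq:kervaire} is pulled back from $\ol X$. Since $\pi$ has degree two, the obstruction vanishes.

If $d$ is odd, then $\theta$ is $2$-adically invertible, and we put $\tau_2:=\iota^*(\theta'\theta^{-1})$. For odd $a$, let $\cK(a)\in H^*(\CP^\infty;\F_2)$ be the class obtained from $\cK$ and the $2$-adic trivialisation $a^{-1}\theta_{1,a}$. We have $\theta_{1,ab}=\theta_{1,a}\cdot[a]^*\theta_{1,b}$, and $[a]^*$ is the identity on mod~$2$ cohomology. So $\cK(ab)=\cK(a)+\cK(b)$, and $\eta^*\cK=\iota^*(\cK(d')+\cK(d))=0$.
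\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}}\label{ss:proofmain}
We use Kreck's cancellation theorem \cite[Theorem~D]{Kreck}. It applies to two closed, simply-connected $2n$-manifolds, $n\geq 3$, with equal Euler characteristics and bordant normal $(n{-}1)$-smoothings in a common normal $(n{-}1)$-type. They are diffeomorphic if $n$ is odd, or if one of them has $S^n\times S^n$ as a connected summand. The following well-known fact provides this summand.

\begin{lemma}\label{lem:summand}
If $n\geq 4$ is even and $d_1\geq 4$, then $S^n\times S^n$ is a connected summand of $X_n(\ud)$.
\end{lemma}

\begin{proof}
At a point of $X_{n+1}(d_2,\dots,d_r)$, choose affine linear functions $y_0,\dots,y_n$ which are local coordinates. Regard
\[y_0^4+y_1^4+y_2^4+y_3^2+\dots+y_n^2\]
as a form of degree $d_1$, and perturb it. This shows that $X_n(\ud)$ contains the Milnor fibre of this polynomial, which is $(n{-}1)$-connected and parallelisable. Up to sign, its intersection form is that of the affine surface $y_0^4+y_1^4+y_2^4=1$. Modulo its radical this is the primitive lattice of a quartic $K3$ surface, which contains a hyperbolic pair. Such a pair is represented by embedded spheres with trivial normal bundles which meet transversely in one point.
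\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A homotopy equivalence $X\# W_g\to X'\# W_{g'}$ pulls $\gamma$ back to $\gamma^{\pm1}$, because both second cohomology groups are generated by $c_1(\gamma)$. Evaluating $c_1(\gamma)^n$ shows that $d=d'$. For even $n$ it also shows that the orientation is preserved, which gives (iii). The fibre homotopy type of the stable normal bundle is a homotopy invariant~\cite{Atiyah}, and $\gamma^a\cong\gamma^{-a}$ as real bundles. So $V'-V$ is fibre homotopically trivial over $X\# W_g$. The inclusion of $\CP^{\lfloor n/2\rfloor}$ in $\CP^\infty$ lifts to this manifold, which gives (ii). When $g=g'=0$ we also have (iv).

Conversely, assume (i)--(iii), and take $Y\to X$ as in Proposition~\ref{prop:normal}. The normal $(n{-}1)$-type of $X'$ is $\CP^\infty\times BO\an{n{+}1}$, with the bundle $V'-(n{+}1)\gamma$ on the first factor \cite[Proposition~3]{Kreck}, and $Y$ is bordant to $X'$ over it. If $n$ is even, the surgery obstruction of $Y\to X$ is $(\sign(X')-\sign(X))/8=0$. If $n\geq5$ is odd, we have arranged that it vanishes. If $n=3$, we can remove it by adding to $Y$ a copy of $S^3\times S^3$ with a framing of Kervaire invariant one. This bounds as a spin manifold, so the bordism class over the normal $2$-type is unchanged.

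By surgery~\cite{Browder} we may therefore assume that $Y\to X$ is a homotopy equivalence. Then $Y$ and $X'$ have bordant normal $(n{-}1)$-smoothings. By \cite[Theorem~C]{Kreck},
\[X\# W_g\simeq Y\# W_g\cong X'\# W_{g'}\]
for some $g$ and $g'$.

Assume also (iv). If all entries of $\ud$ and $\ud'$ are at most $3$, then (i) implies that the lists agree up to order and entries equal to $1$, so $X\cong X'$. Otherwise we may assume by symmetry that $\ud'$ has an entry which is at least $4$. The cancellation theorem, with Lemma~\ref{lem:summand} if $n$ is even, gives $X\simeq Y\cong X'$.
\end{proof}

\section{Power maps over complex projective spaces}\label{s:power}

This section is devoted to Theorem~\ref{thm:power}. Section~\ref{ss:facts} collects the classical results that we use. In Sections~\ref{ss:groups} and~\ref{ss:difference} we introduce a class which measures the difference between two sections modulo a given Adams filtration. In Sections~\ref{ss:reduction} and~\ref{ss:estimate} we reduce to prime power degrees and estimate the denominators of a power series. We carry out the iteration in Section~\ref{ss:iteration}.

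Fix a prime $p$. Throughout this section all spectra, spherical fibrations, $K$-groups and their classifying spaces are $p$-completed. We write $v$ for the $p$-adic valuation and $B:=\CP^\infty$.

\subsection{The $J$-homomorphism and the Adams filtration}\label{ss:facts}
We use complex $K$-theory for odd $p$ and real $K$-theory for $p=2$, with the following notation.
\[
\begin{array}{c|cccccc}
 & K & BK & z & \omega & \beta & q\\ \hline
p\text{ odd} & KU & BU & \gamma-1 & 1 & 1 & \text{a primitive root mod }p^2\\
p=2 & KO & BSO & \gamma+\gamma^{-1}-2 & 2 & 4 & 3
\end{array}
\]
Real classes are named here by their complexifications. We have $K(B)=\Lambda:=\Z_p[[z]]$. We say that $z^j$ has \emph{weight} $\omega j$. Write $\psi^pz=z\Phi$, so that $\Phi=((1+z)^p-1)/z$ for odd $p$ and $\Phi=z+4$ for $p=2$. For the bundle
\begin{equation}\label{eq:E}
E=u\gamma^p\oplus(m-u)\gamma,\qquad\text{with }\beta\mid u\text{ and }\beta\mid m,
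\end{equation}
the Thom isomorphism identifies $\wt K(B^E)$ with the ideal $\varepsilon_E\Lambda$, where $\varepsilon_E:=z^{m/\omega}\Phi^{u/\omega}$.

\medskip\noindent\textbf{(A) The kernel of $J$.}
By the Adams conjecture \cite{Quillen,Sullivan}, the composite of $\psi^q-1\colon BK\to BK$ with $BK\to BSG$ is null-homotopic. We fix a based null-homotopy. Conversely, a class in $\wt K(\CP^\ell)$ with trivial spherical fibration lies in the image of $\psi^q-1$ \cite{AdamsJ}. (For odd $p$ the complex statement follows from the real one, because the image of $\psi^q-1$ contains that of $\psi^{-1}-1$.)

\medskip\noindent\textbf{(B) The vanishing line.}
For a multiple $m$ of $\beta$, set
\[s(m):=\begin{cases}\lfloor m/(p-1)\rfloor+1 & p\text{ odd},\\ m & p=2.\end{cases}\]
Over the Steenrod algebra, $\Ext^{s,s+2j}(\F_p,\F_p)=0$ whenever $0<j<m$ and $s\geq s(m)$. Indeed, for odd $p$ the groups of filtration at least $s$ vanish in positive stems less than $2(p{-}1)s-2$. For $p=2$ and $4\mid s$ they vanish in positive stems less than $2s-1$. See \cite[Theorem~3.4.5]{Ravenel}.

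\medskip\noindent\textbf{(C) Connective covers.}
For odd $p$ let $C_l:=BU\an{2(p{-}1)l}$. For $p=2$ let $C_l:=BO\an{n_l}$, where $n_l$ is the $l$th positive integer congruent to $0,1,2$ or $4$ modulo $8$. The map $C_{l+1}\to C_l$ is zero on reduced mod~$p$ cohomology in degrees less than $2^l$ if $p=2$, by Stong~\cite{Stong}, and in degrees less than $2p^l$ if $p$ is odd, by Singer~\cite{Singer}; compare \cite[Section~10]{BHS}.

In more detail, Singer shows that $H^*(BU\an{2j};\F_p)$ is generated as an algebra over the Steenrod algebra by classes of degree less than $2j+2(p{-}1)$ and by the image of $H^*(BU;\F_p)$. This image is generated in degrees $2i$ for which the base $p$ digit sum of $i-1$ is at least $j-1$. Applying the first statement to $C_l$ and the second to $C_{l+1}$ gives the stated range.

The letter $N$ will always denote a number $p^j-1$ with $j\geq2$, and we put $e(N):=j+\omega-1$. Thus for $l\geq e(N)$ the map $C_{l+1}\to C_l$ is zero on reduced cohomology in degrees at most $2N+1$.

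\medskip

Let $H:=H\F_p$, and let $I$ be the fibre of $\Sp\to H$. The smash powers $I^s$ form the Adams tower, where $I^{s+1}\to I^s$ removes the last factor. Set
\[T_{s,N}:=\tau_{\leq 2N}(\Sp/I^s).\]
Then $T_{0,N}=0$ and $T_{1,N}=H$. The map from $I^s\wedge H$ to the fibre of $T_{s+1,N}\to T_{s,N}$ is onto on homotopy groups. So this fibre is a finite wedge of spectra $\Sigma^jH$ with $0\leq j\leq 2N$. We call it a \emph{layer}. By induction on $j$, a map to a spectrum built from $j$ layers becomes null when precomposed with $j$ maps that are zero on mod~$p$ cohomology.

Since $I$ is connective, there are pairings $I^f\wedge T_{t,N}\to T_{f+t,N}$ extending $I^f\to\Sp$. They are associative, and compatible with lowering $t$ and $N$. A section of degree $p$ lifts to $I$, so a product of $f$ such sections lifts to $I^f$. We fix a lift of $c:=\theta_{1,p}$.

\begin{lemma}\label{lem:vanish}
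Let $A'$ be a spectrum of finite type with cells in even, non-negative dimensions and at most one $0$-cell. Let $A$ be a skeleton of dimension less than $2m$, and let $s\geq\max(1,s(m))$. Suppose that $\varphi\colon A\to I^s$ has degree zero on the $0$-cell, if there is one. Then $\varphi$ extends to a map $A'\to I^s$ whose composite with $I^s\to\Sp$ is null.
\end{lemma}

\begin{proof}
The map $\pi_0(I^s)\to\pi_0(\Sp)$ is injective, so we may collapse the $0$-cell. By (B) and induction over the cells, the $E_2$-term of the Adams spectral sequence for $[A,\Sp]$ vanishes in filtrations at least $s$. So the class of $\varphi$ in $E_1$ is $d_1y$ for some $y\colon A\to\Sigma^{-1}I^{s-1}\wedge H$. Let $\partial y\colon A\to I^s$ be its image under the boundary map. Then $\varphi-\partial y$ lifts to $I^{s+1}$. Repeating the argument, it lifts to every $I^{s'}$, and so it is null. Finally, $y$ extends over $A'$ because $H^*(A';\F_p)\to H^*(A;\F_p)$ is onto.
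\end{proof}

In particular, two sections over $\CP^\ell$ of the same fibration and the same degree are equal if their difference lifts to $I^{s(m)}$ for some $m>\ell$.

\subsection{Sections relative to a sphere bundle}\label{ss:groups}
Let $V$ be a virtual bundle of rank zero over $B$. Let $E$ be as in \eqref{eq:E}, with sphere bundle $SE$. Define $\cG_{s,N}(E)=\cG_{s,N}(E;V)$ to be the group of homotopy classes of maps of arrows
\[\big(SE^{-V}\to B^{-V}\big)\longrightarrow\big(\Sp\to T_{s,N}\big).\]
An element is represented by a section over $B$ with coefficients in $T_{s,N}$, together with a lift to $\Sp$ over $SE$. Every $\sigma\in\pi^0(B;V)$ gives a class $[\sigma]\in\cG_{s,N}(E)$.

These groups are functorial for lowering $s$ and $N$, for pulling back along $[p]$, and contravariantly for maps of sphere bundles over $B$. Multiplication by the lift of $c$ gives maps
\[\cG_{s,N}(E;V)\to\cG_{s+1,N}(E;V+\gamma^p-\gamma).\]
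The cofibre of $SE^{-V}\to B^{-V}$ is $B^{E-V}$. So for $s\leq s'$ and $N\leq N'$ there is a natural exact sequence
\begin{equation}\label{eq:exact}
\big[B^{E-V},\operatorname{fibre}(T_{s',N'}\to T_{s,N})\big]\to\cG_{s',N'}(E)\to\cG_{s,N}(E).
\end{equation}

\begin{lemma}\label{lem:moves}
Let $s\geq 1$, and let $E$ have complex rank $m$.
\begin{enumerate}
\item Let $E'$ be obtained from $E$ by replacing $\beta$ copies of $\gamma^p$ with copies of $\gamma$, and let $s\leq s'\leq s+\beta$. If $\Delta\in\cG_{s',N}(E)$ maps to zero in $\cG_{s,N}(E)$, then its pullback to $\cG_{s',N}(E')$ along the power map $SE'\to SE$ is zero.
\item Let $E'=E\oplus l\gamma$, where $m+l\leq N+1$ and $s(m+l)\leq s$. Suppose that $\Delta\in\cG_{s,N}(E')$ has degree zero over $SE'$ and maps to zero in $\cG_{s,N}(E)$. Then $\Delta=0$.
\item Let $N\leq N'$ and $m+s\leq N+2$. If $\Delta\in\cG_{s,N'}(m\gamma)$ maps to zero in $\cG_{s,N}(m\gamma)$, then $[p]^*\Delta=0$ in $\cG_{s,N'}(m\gamma^p;[p]^*V)$.
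\end{enumerate}
\end{lemma}

\begin{proof}
(1) A power map $\gamma\to\gamma^p$ multiplies the Thom class by $p$. So $B^{E'-V}\to B^{E-V}$ is a composite of $\beta$ maps which are zero on mod~$p$ cohomology. The fibre in \eqref{eq:exact} has at most $\beta$ layers.

(2) Let $I'$ be the fibre of $\Sp\to T_{s,N}$. Then $\cG_{s,N}(E)$ is $\pi_0$ of the cofibre of the map of function spectra $F(B^{E-V},I')\to F(B^{-V},\Sp)$, and similarly for $E'$. Let $A:=(\CP^{l-1})^{E-V}$. This is a skeleton of $B^{E-V}$ with quotient $B^{E'-V}$, so we obtain an exact sequence
\[[A,I']\to\cG_{s,N}(E')\to\cG_{s,N}(E).\]
If $\varphi\colon A\to I'$ extends over $B^{E-V}$, then its image is the class of the section $B^{-V}\to B^{E-V}\to I'\to\Sp$.

Choose $\varphi$ mapping to $\Delta$. It lifts to $I^s$, because $\dim A\leq 2N$. If $m=0$, then $A=(SE')^{-V}$ and $\varphi$ has degree zero on the $0$-cell. Otherwise $A$ has no $0$-cell. By Lemma~\ref{lem:vanish}, $\varphi$ has an extension for which the above section is null.

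(3) By \eqref{eq:exact}, $\Delta$ comes from a map $B^{m\gamma-V}\to T_{s,N'}$ which is null on the $2N$-skeleton. This map factors through $B^{(N+1)\gamma-V}$. Put $l:=N+1-m\geq s-1$. The pullback along $[p]$ factors as
\[B^{m\gamma^p-[p]^*V}\to B^{m\gamma^p+l\gamma-[p]^*V}\to B^{(N+1)\gamma^p-[p]^*V}\to T_{s,N'}.\]
The last map has $0$-connected source, so it lifts to the fibre of $T_{s,N'}\to H$, which has $s-1$ layers. The middle map is a composite of $l$ maps which are zero on mod~$p$ cohomology. Hence the composite is null.
\end{proof}

\subsection{The difference class}\label{ss:difference}
Let $\sigma$ and $\sigma'$ be sections of $S^V$ and $S^{V'}$ over $B$ of the same degree, each with a chosen lift to $I^f$, where $f\geq1$. A \emph{comparison over $E$} is a pair $(\kappa,\phi)$ consisting of
\begin{itemize}
\item a based map $\kappa\colon B^E\to BK$, that is, a stable bundle over $B$ trivialised over $SE$;
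\item a degree one equivalence $\phi\colon S^{V'-V}\to S^\kappa$ over $B$.
\end{itemize}
For $t\geq0$, call $(m,t,N)$ \emph{admissible} if
\[t\leq1\qquad\text{or}\qquad t+e(N)\leq\lfloor m/(p-1)\rfloor.\]

\begin{proposition}\label{prop:difference}
To a comparison over a bundle $E$ of rank $m$, and an admissible $(m,t,N)$, one can assign a class $\Delta_{t,N}(E,\kappa,\phi)\in\cG_{f+t,N}(E;V)$ of degree zero over $SE$, with the following properties.
\begin{enumerate}
\item It is invariant under homotopies of comparisons. Whenever both classes are defined, it is compatible with lowering $t$ and $N$, with maps of sphere bundles over $B$, with $[p]^*$, and with multiplying $\sigma$, $\sigma'$ and their lifts by $c$.
\item If $\kappa\simeq\kappa'+(\psi^q-1)\mu$ for based maps $\kappa',\mu\colon B^E\to BK$, then there is a $\phi'$ with $\Delta_{t,N}(E,\kappa',\phi')=\Delta_{t,N}(E,\kappa,\phi)$.
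\item If $m\leq N+1$ and $s(m)\leq f$, then $\Delta_{0,N}(m\gamma,\kappa,\phi)=0$.
\item Suppose that $\Delta_{t,N}(m\gamma,\kappa,\phi)=0$, and that $\kappa$ is null-homotopic on the $2\ell$-skeleton of $B^{m\gamma}$. If $\ell<\ol m\leq N+1$ and $s(\ol m)\leq f+t$ for some multiple $\ol m$ of $\beta$, then $\sigma$ and $\sigma'$ are $p$-equivalent over $\CP^\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first construct Thom classes with values in $T_{t,N}$. Let $Q_1\leftarrow Q_2\leftarrow\cdots$ be based, connected spaces over $BSG$. Suppose that the maps are zero on reduced mod~$p$ cohomology in degrees at most $2N+1$. Write $MQ_t$ for the Thom spectra, with bottom cell $\Sp\to MQ_t$. A \emph{Thom system} is a sequence of maps $U_t\colon MQ_t\to T_{t,N}$ under $\Sp$, such that the two maps $MQ_{t+1}\to T_{t,N}$ given by $U_t$ and $U_{t+1}$ are homotopic under $\Sp$.

A Thom system exists. Let $U_1$ be the mod~$p$ Thom class. The obstruction to lifting $U_t$ to $T_{t+1,N}$ under $\Sp$ is a map from $MQ_t/\Sp$ to the suspension of a layer. It vanishes on $MQ_{t+1}/\Sp$, which gives $U_{t+1}$.

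Moreover, for any two Thom systems, $U_t$ and $U_t'$ become homotopic under $\Sp$ on $MQ_{t+1}$. This is clear for $t=1$. If it holds for $t$, then the difference $U_{t+1}-U'_{t+1}\colon MQ_{t+1}/\Sp\to T_{t+1,N}$ lifts to a layer. So it vanishes on $MQ_{t+2}/\Sp$.

By (C) we may apply this to $Q_t=C_{e(N)+t-1}$. For $t\geq2$ put $C:=C_{e(N)+t}$, and restrict $U_t$ to $MC$. For $t\leq1$ put $C:=BK$, and let $U_t$ be zero or the mod~$p$ Thom class. Since $B^E$ is $(2m{-}1)$-connected, admissibility implies that $\kappa$ lifts to $C$, uniquely up to contractible choice. The lift of $\sigma'$, followed by $\phi$, gives the first of the maps of arrows
\begin{align*}
(SE^{-V}\to B^{-V})&\longrightarrow I^f\wedge(SE^{\kappa}\to B^{\kappa})\longrightarrow I^f\wedge(\Sp\to MC)\\
&\xrightarrow{\ U_t\ } I^f\wedge(\Sp\to T_{t,N})\longrightarrow(\Sp\to T_{f+t,N}).
\end{align*}
Define $\Delta_{t,N}(E,\kappa,\phi)$ to be the class of this composite minus $[\sigma]$.

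(1) Everything is immediate from the construction except compatibility with lowering $N$. If $N\leq N'$, the Thom systems chosen for $N$ and $N'$ both give $T_{t,N}$-valued Thom systems on the spaces $C_{e(N')+t-1}$. By uniqueness they agree on $C_{e(N')+t}$.

(2) Define $\phi'$ using $\phi$ and the trivialisation of $S^{(\psi^q-1)\mu}$ fixed in (A). For $t\leq1$ there is nothing more to prove. For $t\geq2$, consider the spaces $Q_t\times Q_t$ with the universal bundle $\kappa'+(\psi^q-1)\mu$. By the K\"unneth theorem they satisfy the hypothesis above. They carry two Thom systems. One is pulled back along the map $Q_t\times Q_t\to Q_t$ classifying this bundle. The other first trivialises $(\psi^q-1)\mu$ and then applies $U_t$ to $\kappa'$. They agree on $C\times C$, through which $(\kappa',\mu)$ factors.

(3) The image of the class in $\cG_{f,N}(0)=[B^{-V},T_{f,N}]$ is zero, because $T_{0,N}=0$ and $\sigma$ lifts to $I^f$. Apply Lemma~\ref{lem:moves}~(2).

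(4) The null-homotopy lifts to $C$. It gives a trivialisation of $\kappa$ over $\CP^\ell$ under which $U_t$ becomes the unit. Together with $\phi$, this identifies $S^{V'}$ with $S^V$ over $\CP^\ell$, in such a way that $\sigma'-\sigma$ maps to zero in $T_{f+t,N}$. Since $\ell\leq N$, this difference lifts to $I^{f+t}$. It is zero by Lemma~\ref{lem:vanish}.
\end{proof}

\subsection{Reduction to prime power degrees}\label{ss:reduction}
If $p\nmid j$, then $\theta_{p^a,jp^a}$ is $j$ times a section of degree one. So, up to multiplication by a section of degree one over $B$, the section $\theta(\ud)$ is the prime-to-$p$ part of $d$ times $\prod_i\theta_{1,p^{v(d_i)}}$. The analogous statement holds for $\ol\theta(\ud)$. In particular, the $p$-completed spherical fibration of $V(\ud)$ depends only on the numbers $v(d_i)$.

To prove Theorem~\ref{thm:power} we may therefore assume that all degrees are powers of $p$. Add entries equal to $1$ until the lists have the same length. Then delete common entries, which is allowed because $p$-equivalence is preserved by multiplication with a common factor. If nothing remains, we are done. Otherwise, after exchanging the lists if necessary, they are
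\[\ud=(p^{b+\alpha_1},\dots,p^{b+\alpha_r})\quad\text{and}\quad\ud'=(p^{b+\alpha'_1},\dots,p^{b+\alpha'_r}),\]
where $b\geq0$, $\min\alpha_j=0$, every $\alpha_j'\geq1$, and $\sum\alpha_j=\sum\alpha'_j\geq r$. Let $r'$ be the number of $j$ with $\alpha_j=0$, and put $k:=v(r')$. Since $r'<r$, we have
\begin{equation}\label{eq:r}
r\geq p^k+1.
\end{equation}

The case $p=2$, $\ell=1$ can be settled at once. The lists $(1,4)$ and $(2,2)$ are distinguished by $w_2$, so $8\mid d$. After any oriented identification of the two fibrations over $\CP^1$, the difference of the sections has degree zero and lifts to $I^3$. It vanishes by the proof of Lemma~\ref{lem:vanish}, since $\Ext^{s,s+2}(\F_2,\F_2)=0$ for $s\geq3$. So when $p=2$ we assume that $\ell\geq2$, and we prove part~(2) of the theorem, which implies part~(1).

For $0\leq i\leq b$ define sections $\sigma_i$ of bundles $V_i$ by
\[\sigma_0:=\theta(p^{\alpha_1},\dots,p^{\alpha_r}),\qquad\sigma_i:=c^{r_i}\cdot[p]^*\sigma_{i-1},\]
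and define $\sigma'_i$ and $V_i'$ likewise. Here $r_i:=r$, except that $r_b:=r-1$ when $p=2$. If $b\geq1$, then $\sigma_b$ and $\sigma_b'$ are the two sections that we must compare. Choose lifts of $\sigma_0$ and $\sigma_0'$ to $I^r$. They induce lifts of $\sigma_i$ and $\sigma'_i$ to $I^{f_i}$, where $f_i:=r+r_1+\dots+r_i$.

Let $\kappa_i\in z\Lambda$ be the class of $V'_i-V_i$, so that $\kappa_i=\psi^p\kappa_{i-1}$. The operator $\psi^q-1$ is bijective on $z\Q_p[[z]]$ and preserves the weight of the lowest term. Set
\[\nu_i:=(\psi^q-1)^{-1}\kappa_i\in z\Q_p[[z]].\]
By (A), the hypothesis of Theorem~\ref{thm:power} gives
\begin{equation}\label{eq:hyp}
\kappa_b|_{\CP^\ell}\in(\psi^q-1)\wt K(\CP^\ell).
\end{equation}
In particular, all terms of $\nu_b$ of weight at most $\ell$ are integral.

\subsection{Estimating denominators}\label{ss:estimate}
Let $\cA$ be the ring of series $\rho=\sum a_jz^j\in\Q_p[[z]]$ with $v(a_j)+\omega j/(p-1)\to\infty$. For $\rho\neq0$, let $\lambda(\rho)$ be the minimum of these numbers, and let $j$ be the largest index attaining it. We call $a_jz^j$ the \emph{dominant term}, and define the \emph{degree} and \emph{height} by
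\[\deg\rho:=\omega j,\qquad\hgt\rho:=-v(a_j).\]
Thus $\deg\rho=(p-1)(\lambda(\rho)+\hgt\rho)$. By Gauss's lemma, degree and height are additive under products.

Write $\gamma=e^x$, so that $\psi^jx=jx$. The series $z$, $\Phi$ and $(px)^\omega$ lie in $\cA$ and have height zero. Their degrees are $\omega$, $(p-1)\omega$ and $p\omega$ respectively. For the last one, use $x=\log(1+z)$ if $p$ is odd, and
\[x^2=\sum_{j\geq1}(-1)^{j-1}\frac{2z^j}{j^2\binom{2j}{j}}\quad\text{if }p=2.\]
We will use the following rule, which follows by comparing dominant terms.
\begin{itemize}
\item[$(*)$] Let $y\in\cA$ have height zero and degree $D>0$, and suppose that $v(a_j)+jD/(p-1)\to\infty$. Let $j$ be the largest index minimising this expression. Then $\sum a_iy^i$ lies in $\cA$ and has degree $jD$ and height $-v(a_j)$.
\end{itemize}

\begin{lemma}\label{lem:edge}
The series $\nu_0$ has a non-integral term. The weight $m_0$ of the lowest such term satisfies $m_0\leq(p-1)(k+1)$ if $p$ is odd, and $m_0\leq k+2$ if $p=2$.
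\end{lemma}

\begin{proof}
If all terms of weight less than $m$ are integral, with $\omega\mid m$, then $\kappa_0\in(\psi^q-1)\Lambda+z^{m/\omega}\Lambda$. Substitute a primitive $p$th root of unity for $\gamma$, and take the trace to $\Q_p$. This functional annihilates $(\psi^q-1)\Lambda$, and its values on $z^{m/\omega}\Lambda$ have valuation at least $m/(p-1)$. On $\kappa_0$ it takes the value $pr'$ if $p$ is odd, and $4r'$ if $p=2$.
\end{proof}

Let $F_0$ be obtained from $\nu_0$ by deleting the terms of weight less than $m_0$. Put $i_*:=1$ and $F_*:=\psi^pF_0$, unless $p=2$ and $k=0$, in which case put $i_*:=2$ and $F_*:=\nu_2$. Then $F_*\equiv\nu_{i_*}$ modulo $z\Lambda$. Let
\[D_i:=(p-1)p^{i+k}.\]

\begin{lemma}\label{lem:height}
The series $F_*$ lies in $\cA$. Its degree is a multiple of $\beta$ and is at most $D_{i_*}$, and its height $h$ is positive. Set
\[\delta:=\begin{cases}h-1&p\text{ odd},\\ 4\lfloor(h+1)/4\rfloor&p=2.\end{cases}\]
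If $p$ is odd, then $\delta\leq3k/2$. If $p=2$, then $\delta\leq2^k$, and $\delta=0$ for $k\leq1$. In all cases $\delta\leq r-1$. Finally, if $p=2$ and $k=0$, then the weight $2$ term of $\nu_1$ is not integral.
\end{lemma}

\begin{proof}
Let $w(j):=v(q^j-1)$. For odd $p$ this is $1+v(j)$ if $(p-1)\mid j$, and zero otherwise. For $p=2$ and even $j$ it is $2+v(j)$.

Write $F_0=\sum_{j\geq m_0}b_jx^j$. We have $(\psi^q-1)F_0\in z^{m_0/\omega}\Lambda$. Since $v(j!)\leq(j-1)/(p-1)$, the coefficient of $x^j$ in an element of this ideal has valuation at least $-(j-m_0)/(p-1)$. Hence
\begin{equation}\label{eq:bj}
v(b_j)\geq-\frac{j-m_0}{p-1}-w(j).
\end{equation}
So $(*)$ applies to $\psi^pF_0=\sum b_j(px)^j$. This series has degree $pj_0$ and height $h_0:=-v(b_{j_0})$, where $j_0$ is the largest index minimising $v(b_j)+pj/(p-1)$. Since $v(b_{m_0})\leq-1$, we obtain
\[1+\frac{p(j_0-m_0)}{p-1}\leq h_0\leq\frac{j_0-m_0}{p-1}+w(j_0).\]
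It follows that
\begin{equation}\label{eq:j0}
0\leq j_0-m_0\leq w(j_0)-1\quad\text{and}\quad1\leq h_0\leq w(j_0)+\frac{w(j_0)-1}{p-1}.
\end{equation}

\emph{Suppose that $p$ is odd.} By \eqref{eq:j0} and Lemma~\ref{lem:edge}, $j_0=(p-1)y$ for an integer $y$ with $y\leq k+1+\frac12\log_py$. As $p^k\geq2k+1$, this forces $y\leq p^k$. So $pj_0\leq D_1$ and $w(j_0)\leq k+1$, and therefore $h\leq1+3k/2$.

\emph{Suppose that $p=2$ and $k\geq4$.} Now $j_0\leq k+3+\log_2j_0$, which forces $j_0<2^k$. So $2j_0\leq D_1$ and $w(j_0)\leq k+1$. Hence $h\leq2k+1$ and $\delta\leq2k+2\leq2^k$.

\emph{Suppose that $p=2$ and $k\leq3$.} We use the formula
\[\nu_0=\sum_{j\geq2\text{ even}}\frac{2S_j}{j!\,(3^j-1)}\,x^j,\qquad S_j:=\sum_i\big(2^{j\alpha'_i}-2^{j\alpha_i}\big)\equiv-r'\pmod{2^j}.\]
Consider the valuation of the coefficient of $x^j$, plus $2j$. This equals $v(S_2)+1$ for $j=2$ and $k+2$ for $j=4$. For $j\geq6$ it is at least $k+j-v(j)\geq k+5$.

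If $v(S_2)\leq2$, then $v(S_2)=\min(k,2)$. So $F_0=\nu_0$, $j_0=2$ and $h_0=3-v(S_2)$. For $k\geq1$ this gives $\deg F_*=4$ and $\delta=0$. For $k=0$, passing from $\nu_0$ to $\nu_1$ multiplies the coefficient of $x^j$ by $2^j$. The coefficient of $x^2$ then has valuation $-1$, and $j=2$ still gives the unique minimum. So $\nu_2$ has degree $4=D_2$ and height $1$.

If $v(S_2)\geq3$, then $k\in\{2,3\}$, and we subtract the integral term $(S_2/8)z$. For this term the quantity considered above is at least $j+2>k+2$ when $j\geq4$. So $m_0=j_0=4$ and $h=6-k\leq4$. Hence $\deg F_*=8\leq D_1$ and $\delta=4$.

The inequality $\delta\leq r-1$ now follows from \eqref{eq:r}.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:power}}\label{ss:iteration}
First suppose that $b=0$, so that $\ell<m_0$. Choose any oriented identification of the two spherical fibrations over $\CP^\ell$. If $p$ is odd, both sections lift to $I^r$, and $s(m_0)\leq k+2\leq r$. If $p=2$, both of the sections $\ol\theta$ and $\ol\theta{}'$ lift to $I^{r-1}$. In this case $4\leq m_0\leq k+2$, so $\ell<2^k=s(2^k)\leq r-1$. Either way the sections agree by Lemma~\ref{lem:vanish}.

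The case $p=2$, $k=0$, $b=1$ is excluded by the last assertion of Lemma~\ref{lem:height}, because $\ell\geq2$. So we may assume that $b\geq i_*$. For $i_*\leq i\leq b$ put
\[N_i:=p^{i+k+1}-1,\quad\text{except that}\quad N_b:=2^{b+k}-1\text{ when }p=2.\]
This sequence is non-decreasing, and it satisfies
\begin{equation}\label{eq:N}
\begin{gathered}
D_i\leq N_i+1,\qquad D_i+s(D_i)\leq N_i+2\ \text{ for }i<b,\\
f_i-e(N_i)=r(i+1)-i-k-\omega.
\end{gathered}
\end{equation}

\begin{definition}
A \emph{state at stage $i$} is a quadruple $(E,\rho,\kappa,\phi)$ such that:
\begin{enumerate}
\item $E=u\gamma^p\oplus(m-u)\gamma$ is as in \eqref{eq:E};
\item $\rho\in\cA$ satisfies $1\leq\hgt\rho\leq h$ and $\beta\mid\deg\rho$;
\item $F:=\varepsilon_E\rho$ satisfies $F\equiv\nu_i$ modulo $z\Lambda$, and $\deg F\leq D_i$;
\item $(\kappa,\phi)$ is a comparison of $\sigma_i$ and $\sigma_i'$ over $E$, and $\kappa$ represents $(\psi^q-1)F$.
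\end{enumerate}
We put $\ol m:=m+\deg\rho$ and $t:=\max(0,s(\ol m)-f_i)$. The state is \emph{good} if $(m,t,N_i)$ is admissible and $\Delta_{t,N_i}(E,\kappa,\phi)=0$. It is \emph{saturated} if the lowest nonzero term of $\rho$ is non-integral and has weight less than $\beta$.
\end{definition}

Note that $m\leq\ol m\leq\deg F\leq D_i$. In a saturated state, $\lambda(\rho)\leq-1$ if $p$ is odd and $\lambda(\rho)\leq1$ if $p=2$. By the definition of $\delta$, this gives
\begin{equation}\label{eq:sat}
\deg\rho\leq(p-1)\delta\quad\text{in a saturated state.}
\end{equation}

\begin{lemma}\label{lem:admissible}
If a state at stage $i$ has $\deg\rho\leq(p-1)(\delta+\beta)$, then $(m,t,N_i)$ is admissible.
\end{lemma}

\begin{proof}
We have $s(\ol m)\leq\lfloor m/(p-1)\rfloor+\delta+2\omega$. By \eqref{eq:N}, it is therefore enough to verify one of the inequalities
\[i+k+\delta+3\omega\leq r(i+1)\qquad\text{and}\qquad s(D_i)\leq f_i+1.\]
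If $p$ is odd, the first holds because $i\geq1$, $\delta\leq3k/2$ and $r\geq2k+2$.

Let $p=2$. By \eqref{eq:r}, the first inequality holds if $k+5+\delta\leq2^k(i+1)$. By Lemma~\ref{lem:height} this is true for $k=0$ and $i\geq4$, and for $k\geq1$ and $i\geq2$. In the remaining cases $2^{i+k}\leq(2^k+1)(i+1)\leq f_i+1$, which is the second inequality.
\end{proof}

We now produce a good state, and describe three moves which turn good states into good states.

\medskip\noindent\emph{The initial state.}
If $p=2$, take $E=0$ and $\rho=F_*$ at stage $i_*$. The equivalence $\phi$ is supplied by (A). We have $D_{i_*}\leq r(i_*+1)-1\leq f_{i_*}$, so $t=0$. The state is good by Proposition~\ref{prop:difference}~(3).

If $p$ is odd, then $(\psi^q-1)F_0$ and (A) give a comparison of $\sigma_0$ and $\sigma_0'$ over $m_0\gamma$. Since $s(m_0)\leq k+2\leq f_0$, its class $\Delta_{0,N_1}$ vanishes. Pull back along $[p]$ and multiply by $c^r$. This gives a comparison of $\sigma_1$ and $\sigma_1'$ over $E=m_0\gamma^p$ with $\Delta_{0,N_1}=0$.

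Take $\rho=\psi^p(F_0/z^{m_0})$. By \eqref{eq:bj}, the coefficient of $z^j$ in $F_0$ has valuation at least $-j/(p-1)-O(\log j)$, so $\rho\in\cA$ by $(*)$. We have $\varepsilon_E\rho=F_*$, and we obtain a saturated state at stage $1$. By \eqref{eq:sat}, $s(\ol m)\leq k+2+\delta\leq2r=f_1$. So $t=0$ and the state is good.

\medskip\noindent\emph{Move 1: saturation.}
Given a good state, write $\rho=\mu+z^{l/\omega}\rho'$. Here $\mu$ is the sum of the terms below the lowest non-integral term, and $l$ is the largest multiple of $\beta$ not exceeding the weight of that term. Put $E':=E\oplus l\gamma$ and $F':=\varepsilon_{E'}\rho'=F-\varepsilon_E\mu$. The dominant term of $\rho$ is non-integral, so it is not removed. Thus the height, $\deg F$, $\ol m$ and $t$ are unchanged.

The class $(\psi^q-1)F'=\kappa-(\psi^q-1)(\varepsilon_E\mu)$ lies in $\varepsilon_E\Lambda$, and it has no terms of weight less than $m+l$. As $\Phi(0)\neq0$, it lies in $\varepsilon_{E'}\Lambda$. Represent it by $\kappa'\colon B^{E'}\to BK$. By Proposition~\ref{prop:difference}~(1) and~(2), there is a $\phi'$ such that $\Delta_{t,N_i}(E',\kappa',\phi')$ maps to zero in $\cG_{f_i+t,N_i}(E)$. We have $m+l\leq\ol m\leq N_i+1$ and $s(\ol m)\leq f_i+t$. So this class vanishes by Lemma~\ref{lem:moves}~(2). The new state is good and saturated.

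\medskip\noindent\emph{Move 2: replacing $\gamma^p$ by $\gamma$.}
Suppose that a good state is saturated and has $u>0$. Obtain $E'$ by replacing $\beta$ copies of $\gamma^p$ with copies of $\gamma$. Pull back the comparison along the power map $SE'\to SE$, and put $\rho':=\Phi^{\beta/\omega}\rho$. Then $F$, $m$ and the height are unchanged, while $\ol m$ increases by $(p-1)\beta$. So the new value $t'$ satisfies $t\leq t'\leq t+\beta$.

By \eqref{eq:sat} and Lemma~\ref{lem:admissible}, $(m,t',N_i)$ is admissible. Hence $\Delta_{t',N_i}(E,\kappa,\phi)$ is defined, and it maps to zero in $\cG_{f_i+t,N_i}(E)$. By Lemma~\ref{lem:moves}~(1), the new state is good.

\medskip\noindent\emph{Move 3: passing to the next stage.}
Suppose that a good state at stage $i<b$ is saturated and has $E=m\gamma$. Put $E':=m\gamma^p$ and $\rho':=\psi^p\rho$, so that $F'=\psi^pF$. Pulling back along $[p]$ and multiplying both sections by $c^{r_{i+1}}$ gives a comparison of $\sigma_{i+1}$ and $\sigma'_{i+1}$ over $E'$.

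Write $\rho=\sum a_jz^j$ and apply $(*)$ with $y=z\Phi$. We find $\deg\rho'=p\omega j$ and $\hgt\rho'=-v(a_j)$, where $j$ is the largest index minimising $v(a_j)+p\omega j/(p-1)$. This index is at most that of the dominant term of $\rho$. So $\deg\rho'\leq p\deg\rho$ and
\[\hgt\rho'\leq\omega j/(p-1)-\lambda(\rho)\leq\hgt\rho.\]
Also $\hgt\rho'\geq1$, because the lowest term of $\rho$ is non-integral. So we have a state at stage $i+1$.

If $p$ is odd, then $\rho'(0)=\rho(0)$, so the new state is saturated. If $p=2$, then $\lambda(\rho')\leq3$, so $\deg\rho'$ is a multiple of $4$ which is at most $h+3$. Using \eqref{eq:sat}, we obtain in both cases
\[\deg\rho'\leq(p-1)(\delta+\beta)\quad\text{and}\quad\deg\rho'\leq\deg\rho+(p-1)\delta.\]
By the first inequality, $(m,t',N_{i+1})$ is admissible. By the second, and since $r_{i+1}\geq r-1\geq\delta$, we have $t'\leq t$.

Consider the class $\Delta:=\Delta_{t',N_{i+1}}(m\gamma,\kappa,\phi)$ of the old comparison. By Proposition~\ref{prop:difference}~(1), the new state is good if $[p]^*\Delta=0$. If $t=0$, then $t'=0$ and $s(m)\leq f_i$, so $\Delta=0$ by Proposition~\ref{prop:difference}~(3). If $t>0$, then by \eqref{eq:N}
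\[m+f_i+t'\leq m+s(\ol m)\leq N_i+2.\]
Moreover $\Delta$ maps to zero in $\cG_{f_i+t',N_i}(m\gamma)$, because the old state is good. So $[p]^*\Delta=0$ by Lemma~\ref{lem:moves}~(3).

\medskip\noindent\emph{Conclusion.}
At each stage, apply Move~1, and then alternate Moves~2 and~1 until $u=0$. If $i<b$, continue with Move~3. We arrive at a good, saturated state at stage $b$ with $E=m\gamma$. The lowest term of $F$ is non-integral, and $F\equiv\nu_b$ modulo $\Lambda$. By \eqref{eq:hyp}, this term has weight greater than $\ell$. So $\ell<\deg F=\ol m\leq N_b+1$, and $\kappa=(\psi^q-1)F$ has no terms of weight at most $\ell$.

We claim that $\kappa$ is null-homotopic on the $2\ell$-skeleton of $B^{m\gamma}=\CP^\infty/\CP^{m-1}$. This is clear if $\ell<m$, which is always the case for odd $p$. Otherwise $p=2$ and $m\leq\ell\leq m+1$, so $m\geq4$. By \cite{Fujii}, the torsion subgroup of $\wt{KO}(\CP^\ell)$ has order at most two, and $\wt{KO}{}^{-1}(\CP^{m-1})=0$. The restriction of $\kappa$ to $\CP^\ell$ is torsion, and by \eqref{eq:hyp} it equals $(\psi^3-1)\mu$ for some $\mu$. Since $\psi^3-1$ is rationally injective, $\mu$ is torsion. So $\mu$ is fixed by the automorphism $\psi^3$, and $\kappa|_{\CP^\ell}=0$. The claim follows because $\wt{KO}(\CP^\ell/\CP^{m-1})\to\wt{KO}(\CP^\ell)$ is injective.

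By Proposition~\ref{prop:difference}~(4), the sections $\sigma_b$ and $\sigma'_b$ are $p$-equivalent over $\CP^\ell$. This proves Theorem~\ref{thm:power}, and with it Theorem~\ref{thm:main}. \qed

\begin{remark}\label{rem:example}
Let $p$ be odd, and take $\ud=(p^a,p^{a+2})$ and $\ud'=(p^{a+1},p^{a+1})$. Then $b=a$ and $k=0$, and the proof of Lemma~\ref{lem:height} gives $m_0=p-1$ and $\delta=0$. The three moves do not use \eqref{eq:hyp}. By \eqref{eq:sat}, each application of Moves~2 and~1 raises the rank by exactly $p-1$, so each stage multiplies it by $p$. Hence the lowest non-integral term of $\nu_a$ has weight $(p-1)p^a$. At the other primes both spherical fibrations are trivial. By (A), $J_n(\ud)=J_n(\ud')$ if and only if $\lfloor n/2\rfloor<(p-1)p^a$. This gives the example in the introduction.
\end{remark}

\end{document}
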